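\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BT}{\mathbb T}
\newcommand{\BV}{\mathbb V}\newcommand{\CA}{\mathcal A}\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}\newcommand{\DD}{\mathcal{DD}}\newcommand{\fh}{\mathfrak h}
\newcommand{\bs}{\mathbf s}\newcommand{\sT}{\mathsf T}\newcommand{\sR}{\mathsf R}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\seg}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Double Descent for Arbitrary Arthur Parameters}
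\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70; Secondary 22E55}
\keywords{Eisenstein series, Speh representations, Arthur parameters, residual spectrum, Fourier coefficients}

\begin{abstract}
Let $G$ be a symplectic or special orthogonal group over a number field, not necessarily split. To each elliptic Arthur parameter $\Psi$ of $G$ we attach the iterated residues of an Eisenstein series induced from Speh representations. We prove that their generalized doubling Fourier coefficients span exactly the sum of the representations $\pi\otimes\bar\pi$, where $\pi$ runs over the discrete automorphic representations with parameter $\Psi$, cuspidal or residual. Thus double descent constructs the whole discrete spectrum of $G$.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $G$ be the symplectic or special orthogonal group of a non-degenerate $m$-dimensional space over a number field $F$ with adele ring $\BA$. The discrete automorphic spectrum of $G$ is a direct sum of near equivalence classes $\CA_\Psi$, indexed by the elliptic Arthur parameters
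$$
\Psi=\tau_1[b_1]+\cdots+\tau_r[b_r],\qquad b_1\geq\cdots\geq b_r,
$$
where $\tau_i$ is a self-dual cuspidal representation of $\GL_{n_i}(\BA)$. We show how to obtain every automorphic form in $\CA_\Psi$ from the $\tau_i$.

When all $b_i=1$, the automorphic descent of \cite{GRS11} produces globally generic representations. Ginzburg and Soudry \cite{GS22} reached the non-generic ones by using the generalized doubling integrals of \cite{CFGK19}. For split $G$ and $\Psi=\tau[1]$, they apply a Fourier coefficient to the residue at $s=\frac12$ of an Eisenstein series induced from the Speh representation $\Delta(\tau,m)$. Their main theorem says that the result, the double descent, is a cuspidal, multiplicity free module over $G(\BA)\times G(\BA)$, with one summand for each cuspidal representation lifting to $\tau$. They proposed to treat $\Psi=\tau[b]$ through the residue at $s=\frac b2$, and computed the relevant unramified Jacquet modules. Ito \cite{It25} then proved that this descent is square-integrable, by a criterion which applies to parameters $\tau[b]+\sum_i\tau_i[1]$ with $\tau\neq\tau_i$. It follows that the descent contains $\pi\otimes\bar\pi$ for each cuspidal $\pi$ with parameter $\tau[b]$. The residual representations, and with them the exact decomposition, are left open in \cite{It25}.

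For general $\Psi$, put $n=n_1+\cdots+n_r$, and let $H$ be $\Sp_{2nm}$ or the split $\SO_{2nm}$, according to the type of $G$. Consider the Eisenstein series on $H(\BA)$ induced from
$$
\Delta(\tau_r,m)|\det|^{s_r}\otimes\cdots\otimes\Delta(\tau_1,m)|\det|^{s_1}.
$$
Take its residue at $s_1=b_1/2$, then at $s_2=b_2/2$, and so on. Apply the generalized doubling Fourier coefficient, and let $\DD_\psi(\Psi)$ be the resulting space of functions on $G(\BA)\times G(\BA)$.

\begin{thm}\label{thm0}
Let $\Psi$ be any elliptic Arthur parameter of $G$.
\begin{enumerate}
\item Each of the $r$ poles above is at most simple, and the iterated residues are square-integrable.
\item The space $\DD_\psi(\Psi)$ consists of square-integrable automorphic forms, and
$$
\DD_\psi(\Psi)\cong\bigoplus_\pi\pi\otimes\bar\pi .
$$
Here $\pi$ runs once over the isomorphism classes of irreducible subrepresentations of $\CA_\Psi$, cuspidal or residual.
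\item The functions $g\mapsto\Phi(g,h)$, with $\Phi\in\DD_\psi(\Psi)$ and $h\in G(\BA)$, span $\CA_\Psi$.
\end{enumerate}
\end{thm}

The $\tau_i$ may repeat, the $b_i$ are arbitrary, and $G$ need not be quasi-split. There are two limitations. We do not treat the double covers of symplectic groups, which are included in \cite{GS22}. Also, like \cite{It25}, we use a crude form of the endoscopic classification, stated as (A) in Sec.~1. We do not use the multiplicity formula.

The main difficulty is that the Fourier coefficient of the Eisenstein series cannot be integrated against a residual automorphic form. In Sec.~4 we compute its constant terms in the second variable, up to rapidly decreasing terms. Their exponents are those of the Eisenstein series, shifted by $m/2$. In Sec.~5 we find a Hecke operator which removes the growing terms and does not vanish at $\Psi$. The order of the residues is essential here. This gives a doubling integral for the whole discrete spectrum, which we unfold in Sec.~6. Regularization by such operators goes back to the work of Kudla--Rallis \cite{KR94} and Ichino \cite{Ic01} on the Siegel--Weil formula. The poles are studied in Sec.~3; for $r=1$ compare \cite{JLZ13}. The local results are proved in Sec.~7 and~8, independently of the global ones.

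\section{Preliminaries and notation}

\noindent{\bf 1. The groups}\medskip

Fix a nontrivial character $\psi$ of $F\backslash\BA$. We write $[R]=R(F)\backslash R(\BA)$ and $\nu=|\det|$. Parabolic induction, exponents, and Hecke operators acting on constant terms are normalized. Let $V$ be a symplectic space of dimension $m\geq2$ or a quadratic space of dimension $m\geq3$, and let $G=\Sp(V)$ or $\SO(V)$. Put
$$
(N,\rho)=(m+1,\tfrac m2)\quad\text{or}\quad(N,\rho)=(2[\tfrac m2],\tfrac m2-1),
$$
respectively. Let $V'$ be $V$ with its form negated.

Let $W$ have the basis $w_k$, $|k|<n$, and the symmetric form $(w_k,w_{k'})=(-1)^k\delta_{k,-k'}$. Let $H$ be the symplectic or special orthogonal group of
$$
\BV=(V\otimes W)\oplus V',
$$
and let $\fh$ be its Lie algebra. Give $V\otimes w_k$ weight $k$ and $V'$ weight $0$, and put $U=\exp\fh_{>0}$. Let $\theta\in\fh_{-1}$ kill $V'$ and send $u\otimes w_k$ to $u\otimes w_{k-1}$, where $w_{-n}=0$. The character
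$$
\psi_U(u)=\psi(\tfrac12\tr(\theta\log u))
$$
of $[U]$ is fixed by the elements $t(g,h)=(g\otimes1)\oplus h$, $g,h\in G(\BA)$. For a function $\xi$ on $[H]$, put
$$
\CF_\psi(\xi)(g,h)=\int_{[U]}\xi(u\,t(g,h))\psi_U^{-1}(u)\,du .
$$
This is the coefficient of \cite{CFGK19,GS22}, written without coordinates as in \cite{C21}. In this form the involution $\iota$ of \cite{GS22} is not needed. Unless we say otherwise, $G$ acts through its second copy. Define isotropic subspaces
$$
L^{(k)}=\BV_{\leq k-n}\quad(k<n),\qquad L^{(n)}=\BV_{<0}\oplus\{u\otimes w_0+u:u\in V\}.
$$
Then $\dim L^{(k)}=km$. In particular, $H$ is split.

Fix maximal compact subgroups with $t(K\times K)\subset K_H$. The letter $S$ denotes a finite set of places, containing the Archimedean and dyadic ones, outside which all the data under consideration are unramified.

\medskip\noindent{\bf 2. Parameters}\medskip

For a unitary cuspidal representation $\tau$ of a general linear group and an integer $a'-a\geq0$, the \emph{segment}
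$$
\tau\seg{a}{a'}=\tau\nu^{a+\frac12}+\tau\nu^{a+\frac32}+\cdots+\tau\nu^{a'-\frac12}
$$
has center $(a+a')/2$. Put $\tau[b]=\tau\seg{-b/2}{b/2}$. Sums are isobaric, and we treat them as multisets of cuspidal representations. Such a multiset is determined by almost all of its Satake parameters \cite{JS81}. A sum of segments of center $0$ determines these segments. We use the same notation for unramified characters, and $\subset$ denotes inclusion of multisets. For $v\notin S$, the characters in $\tau_v$ have exponents in $(-\frac12,\frac12)$ \cite{JS81}.

An \emph{elliptic parameter} is a sum $\Psi=\sum_{i=1}^r\tau_i[b_i]$ of distinct segments, with $\tau_i$ self-dual and $\sum n_ib_i=N$, subject to two conditions. Each $\tau_i[b_i]$ has the type, orthogonal or symplectic, of the dual group. If $\omega_i$ is the central character of $\tau_i$, then $\prod\omega_i^{b_i}$ is the discriminant character of $V$ for even orthogonal $G$, and is trivial otherwise. We always take $b_1\geq\cdots\geq b_r$ and $n=\sum n_i$. The partial sums are denoted $\Psi_{\leq j}$, $\Psi_{<j}$, $\Psi_{\geq j}$.

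For $v\notin S$, the Satake parameter $c(\pi_v)$ of an unramified representation of $G(F_v)$ is a multiset of $N$ characters. The regular functions of $c$ form a subalgebra $\BT_v$ of the spherical Hecke algebra. Since $c=c^\vee$, every element of $\BT_v$ is its own transpose. Let $\CA_\Psi$ be the sum of the irreducible spaces $\pi$ of square-integrable automorphic forms such that $c(\pi_v)=\Psi_v$ for almost all $v$. We use the following result.

\smallskip
(A) \emph{For a symplectic or special orthogonal group other than the split $\SO_2$, every irreducible discrete automorphic representation lies in some $\CA_\Psi$. Only finitely many infinitesimal characters occur in each $\CA_\Psi$.}
\smallskip

For quasi-split groups this is contained in \cite[Theorem 1.5.2]{A13}, whose remaining prerequisites are supplied by the preprints \cite{AGIKMS,HD26}. For the other groups see \cite{CZ25,Is24,Shi24}. It is recorded in the present form in \cite[Theorem 2.1, Prop.~2.2]{It25}. By (A), $\CA_\Psi$ is admissible.

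Suppose that $G$ is symplectic and $\Psi=1[m+1]$. Then $\CA_\Psi$ and the space of residues both consist of the constants, and Theorem \ref{thm0} is clear. We exclude this case from now on. The conditions on $\Psi$ then give
\begin{equation}\label{small}
b_i\leq m-1,\qquad\text{and}\qquad\tau_i[b_i]\neq1[m-1]\ \text{ if $G$ is symplectic}.
\end{equation}
The second statement holds because no elliptic sum of rank two and of orthogonal type has trivial determinant.

\medskip\noindent{\bf 3. Eisenstein series}\medskip

Let $P\subset H$ be the stabilizer of $L^{(n_r)}\subset L^{(n_r+n_{r-1})}\subset\cdots\subset L^{(n)}$. Put $\Delta_i=\Delta(\tau_i,m)$, the Speh representation \cite{MW89}. Let $f=f_\bs$ be a smooth, entire section of
$$
\Ind_{P(\BA)}^{H(\BA)}\Delta_r\nu^{s_r}\otimes\cdots\otimes\Delta_1\nu^{s_1}.
$$
The Eisenstein series $E(f,\bs)$ is a meromorphic family of functions of uniform moderate growth, and depends continuously on $f$ \cite{BL24,L08}.

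A function on $[\GL_e]$ has \emph{type} $Y$ if it is a generalized Hecke eigenfunction with the eigenvalues of the isobaric sum $Y$ at almost all places. Consider the constant term of $E(f,\bs)$ along the stabilizer of an isotropic subspace $X$. By the geometric lemma \cite[\S6]{BL24}, it is a finite sum of terms with \emph{labels} $x=(x_i,x_i')_i$, where $x_i,x_i'\geq0$, $x_i+x_i'\leq m$ and $\sum n_i(x_i+x_i')=\dim X$. On $\GL(X)$, the term with label $x$ is a Hecke eigenfunction of type $y(x,\bs)\nu^{-m/2}$, where
\begin{equation}\label{label}
y(x,\bs)=\sum_i\tau_i\seg{s_i}{s_i+x_i}+\sum_i\tau_i\seg{-s_i}{-s_i+x_i'}.
\end{equation}
Indeed, each $\Delta_i$ is cut into three shorter Speh representations. The first goes to $\GL(X)$, the second to the classical factor, and the dual of the third to $\GL(X)$. If the inducing data also contain an automorphic representation of a classical factor, one adds to $y(x,\bs)\nu^{-m/2}$ the type of one of its constant terms.

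\section{Statement of the main theorem}

Put $E_0=E$ and $E_j=\Res_{s_j=b_j/2}E_{j-1}$. Thus $E_j$ is a function of $s_{j+1},\dots,s_r$. The \emph{double descent} of $\Psi$ is
$$
\DD_\psi(\Psi)=\{\CF_\psi(E_r(f)):f\text{ is $K_H$-finite}\}.
$$
Let $\pi$ be an irreducible constituent of $\CA_\Psi$. Choose isometric embeddings $\jmath_1,\dots,\jmath_\mu$ of $\pi$ in $\CA_\Psi$, whose images are orthogonal and span the $\pi$-isotypic part. Let $\mathcal K_\pi$ be the span of the functions
$$
(g,h)\mapsto\sum_{k=1}^\mu\jmath_k(w)(g)\,\overline{\jmath_k(w')(h)},\qquad w,w'\in\pi .
$$
Then $\mathcal K_\pi\cong\pi\otimes\bar\pi$, and $\mathcal K_\pi$ does not depend on the choice of embeddings.

\begin{thm}\label{main}
We have $\DD_\psi(\Psi)=\bigoplus_\pi\mathcal K_\pi$, where $\pi$ runs over the isomorphism classes of irreducible constituents of $\CA_\Psi$.
\end{thm}

This follows from the next two theorems, proved in Sec.~5 and~6.

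\begin{thm}\label{L2}
If $f$ is $K_H$-finite and $g\in G(\BA)$, then $\CF_\psi(E_r(f))(g,\cdot)\in\CA_\Psi$.
\end{thm}

\begin{thm}\label{pair}
Let $\pi$ be an irreducible constituent of $\CA_\Psi$. For each $K_H$-finite $f$ there is an operator $Z_\pi(f)$ of finite rank on $\pi$ such that
$$
\int_{[G]}\CF_\psi(E_r(f))(g,h)\,\jmath(w)(h)\,dh=\jmath(Z_\pi(f)w)(g)
$$
for every embedding $\jmath:\pi\to\CA_\Psi$ and every $w\in\pi$. For some $f$, $Z_\pi(f)\neq0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
The space $\CA_\Psi$ is admissible and closed under complex conjugation. By Theorem \ref{L2}, the functions $\CF_\psi(E_r(f))(g,\cdot)$ therefore lie in a finite-dimensional subspace of $\CA_\Psi$ independent of $g$. Expand them in an orthonormal basis. Theorem \ref{pair} gives the finite sum
$$
\CF_\psi(E_r(f))(g,h)=\sum_\pi\sum_w\sum_k\jmath_k(Z_\pi(f)w)(g)\,\overline{\jmath_k(w)(h)},
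$$
where $w$ runs over an orthonormal basis of $\pi$. Hence $\DD_\psi(\Psi)$ is a submodule of $\bigoplus\mathcal K_\pi$ with nonzero projection to each summand. The summands are irreducible and pairwise non-isomorphic, so equality holds.
\end{proof}

\begin{cor}\label{cor}
The functions $\Phi(\cdot,h)$, with $\Phi\in\DD_\psi(\Psi)$ and $h\in G(\BA)$, span $\CA_\Psi$. If all $b_i=1$, then $\DD_\psi(\Psi)$ is cuspidal.
\end{cor}

\begin{proof}
The vectors $(\jmath_k(w')(h))_k$ span $\BC^\mu$, which gives the first statement. A non-cuspidal form in $\CA_\Psi$ gives, by (A), an inclusion $\tau+\tau^\vee\subset\Psi$ for some cuspidal $\tau$. This is impossible if all $b_i=1$.
\end{proof}

Theorem \ref{thm0} consists of Theorem \ref{main}, this corollary and Prop.~\ref{res} below.

\section{On the residues of the Eisenstein series}

We begin with a global form of the first step in the Langlands classification; compare \cite[\S6]{F98}.

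\begin{lem}\label{lang}
Let $\xi\neq0$ be an automorphic form on a connected reductive group. There is a standard parabolic subgroup $Q$, with Levi part $M$, such that the $M(\BA)$-module generated by the constant term of $\xi$ along $Q$ contains $\sigma\otimes e^\lambda$, with $\sigma$ discrete and $\lambda$ real and dominant. If the group is semisimple and $\xi$ is not square-integrable, then $Q$ can be taken proper.
\end{lem}

\begin{proof}
Let $\mu$ be the real part of a cuspidal exponent of $\xi$ along $Q'$. Langlands' combinatorial lemma gives a unique $Q_\mu\supset Q'$ and a unique dominant $\mu^+\in\mathfrak a_{Q_\mu}^*$ such that $\mu-\mu^+$ is a combination, with strictly negative coefficients, of the simple roots of $Q'$ in the Levi part of $Q_\mu$. Choose $\mu$ with $\|\mu^+\|$ maximal and, subject to this, with $Q=Q_\mu$ minimal. Put $\lambda=\mu^+$.

Take the part of the constant term along $Q$ whose central exponents have real part $\lambda$. Let $\mu'$ be the real part of one of its cuspidal exponents. Then $\|\lambda\|^2=(\mu',\lambda)\leq(\mu'^+,\lambda)$, so $\mu'^+=\lambda$ by maximality. Hence $Q_{\mu'}\subset Q$, and equality holds by minimality. By Langlands' criterion \cite[I.4.11]{MW95}, the central eigenfunctions generated by this part are square-integrable modulo the center. Finally, if $Q$ is the whole semisimple group, then so is every $Q_\mu$, and $\xi$ is square-integrable.
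\end{proof}

For a classical group, $Q$ is the stabilizer of an isotropic flag, and $M=\GL_{e_1}\times\cdots\times\GL_{e_k}\times G_0$, where $G_0$ is not the split $\SO_2$. The flag can be chosen so that $\lambda_1\geq\cdots\geq\lambda_k\geq0$. By \cite{MW89} and (A), the Hecke eigenvalues of $\sigma\otimes e^\lambda$ induce those of
\begin{equation}\label{shape}
Y+Y^\vee+\Psi_0,
\end{equation}
where $Y$ is a sum of segments with centers $\lambda_1,\dots,\lambda_k$ and $\Psi_0$ is an elliptic parameter of $G_0$.

Let $H_j$ be the split group of the same type as $H$ in $2m(n_1+\cdots+n_j)$ variables. Let $\CE_0$ be the trivial representation of $H_0$. Let $\CE_j$ be spanned by the residues at $s=b_j/2$ of the Eisenstein series on $H_j(\BA)$ induced from $\Delta_j\nu^s\otimes\CE_{j-1}$. Put
$$
\Psi_j^+=\sum_{i\leq j}\bigl(\tau_i[m+b_i]+\tau_i[m-b_i]\bigr),
$$
with the additional summand $1[1]$ in the symplectic case.

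\begin{prop}\label{res}
These poles are at most simple. The space $\CE_j$ consists of square-integrable forms with parameter $\Psi_j^+$.
\end{prop}

\begin{proof}
We use induction on $j$, and write $\tau=\tau_j$, $b=b_j$. By density we may take $K$-finite sections. For an isobaric sum $Y$, a unitary cuspidal $\tau'$ and $a>0$, let $D_Y(\tau',a)$ be the multiplicity of $\tau'\nu^a$ in $Y$ minus that of $\tau'\nu^{-a}$. All exponents below are half-integers. So $D_Y\geq0$ for a segment of non-negative center, and $D_Y\leq0$ for a segment of negative center.

Let $Y'\neq0$ be the type of a nonzero component of a constant term of $\CE_{j-1}$. Apply Lemma \ref{lang} to the general linear factor. It writes $Y'$ as a sum of segments with decreasing centers. The first center is negative, since $\CE_{j-1}$ is square-integrable. Hence $D_{Y'}\leq0$. Moreover, let $\tau'\nu^{-a_0}$ be the lowest twist of some $\tau'$ in $Y'$. Then
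\begin{equation}\label{lowest}
a_0>0,\qquad D_{Y'}(\tau',a_0)<0,\qquad2a_0+1=m\pm b_i
\end{equation}
for some $i<j$ with $\tau_i=\tau'$. The last relation follows from \eqref{label} for $H_{j-1}$.

Let $\xi$ be a coefficient of the principal part at $s=b/2$, and suppose that it is not square-integrable. Lemma \ref{lang} gives a nonzero component of a constant term of $\xi$, of type $Y\neq0$ with $D_Y\geq0$. It comes from terms of the Eisenstein series for which $Y=Y_1+Y_2+Y'$, where $Y'$ is zero or as above, and
$$
Y_1=\tau\seg{\tfrac{b-m}2}{\tfrac{b-m}2+x},\qquad Y_2=\tau\seg{-\tfrac{m+b}2}{-\tfrac{m+b}2+x'},\qquad x+x'\leq m.
$$
We have $D_{Y_2}\leq0$. Also, $D_{Y_1}(\tau',a)>0$ only if $\tau'=\tau$ and $\frac{m-b}2<a<\frac{m+b}2$. If $\tau_i=\tau$ and $i<j$, then $b_i>b$, so the number $a_0$ in \eqref{lowest} lies outside this interval. Therefore $Y'=0$. If $x'>0$, then $x<m$ and $D_Y(\tau,\frac{m+b-1}2)=-1$. Therefore $x'=0$, and
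$$
Y=\tau\seg{\tfrac{b-m}2}{a},\qquad\tfrac{m-b}2\leq a\leq\tfrac{m+b}2 .
$$
If $a=\frac{m+b}2$, the only term of this type is the section itself, which has no pole. So $a<\frac{m+b}2$, and \eqref{shape} gives
$$
\Psi_0=\Psi_{j-1}^++\tau\seg{a}{\tfrac{m+b}2}+\tau\seg{-\tfrac{m+b}2}{-a}.
$$
The segment $\tau[2a]$ is not a summand of $\Psi_{j-1}^+$, by the ordering of the $b_i$ and \eqref{small}. Hence $\tau\nu^{a+1/2}$ has greater multiplicity in $\Psi_0$ than $\tau\nu^{a-1/2}$. As $a\geq\frac12$, this cannot happen in a sum of segments of center $0$. We conclude that every coefficient of the principal part is square-integrable.

Suppose that the pole has order $k\geq2$, with Laurent coefficients $\xi_{-k},\xi_{1-k},\dots$. A suitable power sum $\sT$ of the Satake parameter at a place $v\notin S$ acts on the Eisenstein series by a scalar $\lambda(s)$ with $\lambda'(b/2)\neq0$. Then
$$
(\sT-\lambda(b/2))\xi_{1-k}=\lambda'(b/2)\xi_{-k}\neq0,\qquad(\sT-\lambda(b/2))\xi_{-k}=0.
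$$
This is impossible, because $\sT$ is a normal operator on $L^2$. The parameter of $\CE_j$ is read from the inducing data.
\end{proof}

By induction in stages, $E_{j-1}$ has at most a simple pole along $s_j=b_j/2$, and $E_j$ is an Eisenstein series induced from
\begin{equation}\label{stage}
\Delta_r\nu^{s_r}\otimes\cdots\otimes\Delta_{j+1}\nu^{s_{j+1}}\otimes\CE_j .
\end{equation}
Fix $g\in G(\BA)$ and a smooth section $f$, and put
$$
\Phi_j(h)=\CF_\psi(E_j(f,\bs))(g,h).
$$
The next proposition is proved in Sec.~7.

\begin{prop}\label{supp}
Let $v\notin S$. Assume that $j=r$, or that all the $\omega_{i,v}$ are trivial. There is an integer $A$ such that $\sT^A\Phi_j=0$ for all $\bs$, whenever $\sT\in\BT_v$ vanishes at every $c\supset\Psi_{\leq j,v}$.
\end{prop}

\section{Constant terms and exchange of roots}

In this section and the next two, $v\notin S$ is a place where all the $\omega_{i,v}$ are trivial. Let $\varpi$ be a uniformizer, and put $q=|\varpi|^{-1}$.

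Let $B\subset G$ be a minimal parabolic subgroup, and let $X_1\subset\cdots\subset X_l$ be a maximal isotropic flag in $V'$ fixed by $B$. For split even orthogonal groups there are two such flags, and we use both. For $p\in B(\BA)$, let $t_e(p)$ be the absolute value of its action on $X_e/X_{e-1}$. With $t_{l+1}=1$, put
$$
\beta_e=t_e/t_{e+1},\qquad\|p\|=\prod_e\max(1,\beta_e(p)),\qquad\mathfrak S_\kappa=\{p:\beta_e(p)\geq\kappa\text{ for all }e\}.
$$
For small $\kappa>0$, the sets $\mathfrak S_\kappa K$ cover $[G]$.

Let $X=X_e$, with stabilizer $Q_X=M_XN_X$, where $M_X=\GL(X)\times G_0$. The constant term of $\Phi$ along $N_X$ is denoted $\Phi_X$. We call a function $\Xi$ on $B(\BA)\times K$ \emph{negligible} for $X$ if there is an $A$ such that, for all $M$ and $\kappa$,
$$
|\Xi(p,k)|\leq C_{M,\kappa}\,\beta_e(p)^{-M}\|p\|^A,\qquad p\in\mathfrak S_\kappa .
$$
If $\Phi$ has uniform moderate growth, then $\Phi-\Phi_X$ is negligible \cite[I.2.10]{MW95}, because every root in $N_X$ is $\gg\beta_e$ on $\mathfrak S_\kappa$.

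A meromorphic family is negligible if these estimates hold locally uniformly outside a proper analytic subset. By Cauchy's formula, they then hold locally uniformly wherever the family is holomorphic, and they pass to residues. By the Iwasawa decomposition, the spherical Hecke algebra of $M_X(F_v)$ acts through right translations by elements of $B(F_v)$. So it preserves negligibility.

\begin{lem}\label{asym}
Let $\sR$ be a spherical Hecke operator of $\GL(X)(F_v)$, with coefficients in $\BC[q^{\pm s_1},\dots,q^{\pm s_r}]$, which vanishes at $y(x,\bs)_v$ for every label $x$. Then $\sR(\Phi_0)_X$ is negligible.
\end{lem}

\begin{proof}
Grade $\BV$ a second time by the central cocharacter of $\GL(X)$, so that $X$ has degree $1$. Write $\fh_{k,k'}$ for the part of $\fh$ of weight $k$ and degree $k'$. Let $P_X$ be the stabilizer of $X$ in $H$, with unipotent radical $N_X^H$. For $0\leq i<n$, let $U_i$ be the group with Lie algebra
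$$
\mathrm{Lie}(N_X)+\fh_{>0,0}+\fh_{>i,-1}+\fh_{>-i,1}.
$$
The formula for $\psi_U$ defines a character of $[U_i]$ fixed by $M_X$. Let $\CF_i$ be the corresponding Fourier coefficient. Since $U_0=UN_X$, the function $(\Phi_0)_X$ is given by $\CF_0$.

Fix a compact set of pairs $(\bs,k)$, with $k\in K$ and $\bs$ outside the poles. Let $\mathcal V$ be the space of continuous families, over this set, of functions $\xi$ on $[H]$ of uniform moderate growth with a fixed exponent, such that:
\begin{itemize}
\item the family is fixed by $K_{H,v}$ and by an open subgroup at the other finite places;
\item for each $h\in H(\BA)$ with $h_v=1$, the operator $\sR$ kills the normalized constant term $p\mapsto\delta_{P_X}^{-1/2}(p)\xi_{N_X^H}(ph)$ on the Levi part, twisted by the character $\nu^{m/2}$ of $\GL(X)$.
\end{itemize}
By \eqref{label}, the right translates of $E(f,\bs)$ by $t(g,k)$ form an element of $\mathcal V$. The space $\mathcal V$ is stable under translations away from $v$. At each finite level, it is a smooth Fr\'echet representation of the Archimedean group.

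We claim that for $i\leq n-2$ and $\xi\in\mathcal V$ there is a $\xi'\in\mathcal V$ with
\begin{equation}\label{exch}
\CF_i(\xi)(p)=\nu(p)^{-m}\CF_{i+1}(\xi')(p),\qquad p\in M_X(\BA).
\end{equation}
Let $\mathcal Y=\exp\fh_{i+1,-1}$ and $\mathcal Z=\exp(\fh_{-i,1}+\fh_{0,2})$. The form $\tr(\theta[y,z])$ puts $U_i/(U_i\cap U_{i+1})\cong\mathcal Y$ and $U_{i+1}/(U_i\cap U_{i+1})$ in perfect duality. Indeed, $\fh_{\bullet,1}$ is the space of maps from $(X+X^*)^\perp$ to $X$, where $X^*$ is the part of degree $-1$, and $\mathrm{ad}\,\theta$ acts on it by composition. The exchange of roots \cite[Lemma 7.1]{GRS11} gives
$$
\CF_i(\xi)(p)=\int_{\mathcal Y(\BA)}\CF_{i+1}(\xi)(yp)\,dy=\nu(p)^{-m}\int_{\mathcal Y(\BA)}\CF_{i+1}(\xi)(py)\,dy .
$$
By \cite{DM78}, applied to $\mathcal V$, the family $\xi$ is a finite sum of convolutions $R(\alpha)\xi''$, where $\xi''\in\mathcal V$, $\alpha\in C_c^\infty(\mathcal Z(\BA))$, and $\alpha_v$ is the characteristic function of the integral points. We have
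$$
\CF_{i+1}(R(\alpha)\xi'')(py)=\hat\alpha(y)\CF_{i+1}(\xi'')(py),\qquad\hat\alpha(y)=\int\alpha(z)\psi_U(yzy^{-1})\,dz .
$$
The function $\hat\alpha$ is a Schwartz function, and $\hat\alpha_v$ is again the characteristic function of the integral points. So $\xi'=\sum R(\hat\alpha)\xi''$ lies in $\mathcal V$ and satisfies \eqref{exch}.

It remains to treat $\nu^{-m(n-1)}\CF_{n-1}(\xi)$ for $\xi\in\mathcal V$. We have $U_{n-1}=U''N'$, where $U''=\exp\fh_{>0,0}$ and $N'=U_{n-1}\cap N_X^H$. The quotient $N_X^H/N'$ is $\Hom(V,X)$, and $U''$ acts trivially on it. On $\mathfrak S_\kappa$, conjugation by $p^{-1}$ contracts it by a factor $O(\beta_e(p)^{-1})$. The argument of \cite[I.2.10]{MW95} therefore shows that replacing $N'$ by $N_X^H$ changes $\CF_{n-1}(\xi)$ by a negligible function. After this replacement the function is killed by $\sR$, because
$$
\delta_{Q_X}^{-1/2}\nu^{-m(n-1)}=\delta_{P_X}^{-1/2}\nu^{m/2}.\qedhere
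$$
\end{proof}

Let $a_e\in M_X(F_v)$ be the scalar $\varpi^{-1}$ in $\GL(X)$, and put $\mathsf a_X\Xi(p,k)=\delta_B(a_e)^{-1/2}\Xi(pa_e,k)$.

\begin{lem}\label{growth}
Let $\epsilon>0$, and let $\Phi$ be a function of uniform moderate growth on $[G]$. Suppose that for each $X$ there is a monic polynomial $\mathsf p_X$, with roots of absolute value at most $q^\epsilon$, such that $\mathsf p_X(\mathsf a_X)\Phi_X$ is negligible. Then
\begin{equation}\label{temp}
|\Phi(pk)|\leq C\,\delta_B(p)^{1/2}\|p\|^{2\epsilon},\qquad p\in\mathfrak S_\kappa,\ k\in K.
\end{equation}
The estimate is uniform in families for which the hypotheses are uniform.
\end{lem}

\begin{proof}
Write $p=p_0\prod a_e^{k_e}$, with $k_e\geq0$ and $\kappa\leq\beta_e(p_0)<q\kappa$. Regard $\delta_B^{-1/2}\Phi$ as a function $\Xi$ of $(k_1,\dots,k_l)$. All estimates below are uniform in the other variables. Suppose that $\Xi=O(q^{\sum\mu_ik_i})$; this holds for some $\mu_i$.

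Fix $e$ and $\eta>0$. The function $\mathsf p_{X_e}(\mathsf a_{X_e})\Xi$ satisfies the same bound. It is also $O(q^{A\sum k_i-Mk_e})$, for a fixed $A$ and every $M$. A weighted geometric mean of the two bounds shows that it is $O(q^{\sum_{i\neq e}(\mu_i+\eta)k_i-k_e})$. Solving the linear recurrence in $k_e$, we may replace $\mu_e$ by $\epsilon+\eta$, and the other $\mu_i$ by $\mu_i+\eta$. Do this for $e=1,\dots,l$, with $\eta=\epsilon/l$.
\end{proof}

\section{Regularization, and the proof of square-integrability}

A point is called generic if it lies outside a certain proper closed analytic subset. When we consider $\Phi_j$, we set $s_i=b_i/2$ for $i\leq j$, and we put $\mathcal R_j=\BC[q^{\pm s_i}:i>j]$.

\begin{prop}\label{reg}
Let $\bs^*$ be a generic point of $\BC^{r-j}$, or a generic point of the hyperplane $s_{j+1}=b_{j+1}/2$. There are $\sT\in\mathcal R_j\otimes\BT_v$ and monic polynomials $\mathsf p_X$ over $\mathcal R_j$ such that:
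\begin{enumerate}
\item $\sT(\bs^*,\Psi_v)\neq0$;
\item at $\bs^*$, the roots of $\mathsf p_X$ lie in the closed unit disc;
\item $\mathsf p_X(\mathsf a_X)(\sT\Phi_j)_X$ is negligible for each $X$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat one $X$, and then multiply the operators $\sT$. Consider the tensor product of $\mathcal R_j$, the spherical Hecke algebra of $\GL(X)(F_v)$, and the algebra $\BT_v$ of $G_0$. Its points are triples $(\bs,y,c_0)$, and the algebra $\BT_v$ of $G$ acts through $c=y+y^\vee+c_0$. Let $\Sigma_j$ be the zero set of the ideal of those $\sR$ for which $\sR(\Phi_j)_X$ is negligible. It has four properties.
\begin{enumerate}
\item[(a)] On $\Sigma_0$ we have $y=y(x,\bs)_v$ for some label $x$. This is Lemma \ref{asym}.
\item[(b)] $\Sigma_j\subset\Sigma_{j-1}\cap\{s_j=b_j/2\}$, because $\Phi_j$ is the residue of $\Phi_{j-1}$ at a simple pole.
\item[(c)] On $\Sigma_j$ we have $c\supset\Psi_{\leq j,v}$, by Prop.~\ref{supp}.
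\item[(d)] No nonzero $a\in\mathcal R_j$ vanishes on a component of $\Sigma_j$. This follows from the Nullstellensatz, since $a\sR$ lies in the ideal only if $\sR$ does.
\end{enumerate}

Call a label $x$ \emph{long at $i$} if $x_i>0$ or $x_i'>b_i$. Then $y(x,\bs)$ contains $\tau_i\nu^{u_i}$, where $u_i=s_i+\frac12$ if $x_i>0$, and $u_i=-s_i+b_i+\frac12$ otherwise. At $s_i=b_i/2$, both values equal $(b_i+1)/2$. We claim that each point of $\Sigma_j$ has a label $x$ such that $y=y(x,\bs)_v$ and
\begin{equation}\label{long}
c\supset\Psi_{<i,v}+\tau_{i,v}\nu^{u_i}\quad\text{whenever $i\leq j+1$ and $x$ is long at $i$.}
\end{equation}
For $j=0$ this is (a). For $j>0$, (b) and induction give a label satisfying \eqref{long} for $i\leq j$. Outside finitely many values of $q^{s_{j+1}}$, the multisets $\tau_{j+1,v}\nu^{u_{j+1}}$ and $\Psi_{\leq j,v}$ are disjoint. There, (c) gives \eqref{long} for $i=j+1$. These conditions are Zariski closed and there are finitely many labels. So (d) proves the claim.

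Call the index $i$ \emph{free} if $s_i^*$ is generic. For the other indices, $s_i^*=b_i/2$ and $i\leq j+1$. Call $x$ \emph{good} if $x_i=x_i'=0$ for every free $i$, and $x$ is not long at any other $i$. If $x$ is not good, it imposes a closed condition on $(\bs,c)$. This is either $c\supset\tau_{i,v}\nu^{\pm s_i+1/2}$ for a free $i$, or \eqref{long} for an $i$ which is not free.

The point $(\bs^*,\Psi_v)$ satisfies neither condition. For the first, this is the genericity of $s_i^*$. The second would give $\tau_{i,v}\nu^{(b_i+1)/2}\subset\Psi_{\geq i,v}$. But $\tau_{i,v}$ is self-dual, so the left side has an exponent $\geq(b_i+1)/2$, whereas all exponents on the right are less than $b_i/2$.

Choose $\sT$ which vanishes on these finitely many closed sets but not at $(\bs^*,\Psi_v)$. Let $\lambda_x(\bs)$ be the value of $\mathsf a_X$ at $y(x,\bs)_v$. For good $x$,
$$
|\lambda_x(\bs^*)|=q^{\sum_in_ix_i'(x_i'-b_i)/2}\leq1.
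$$
The element $\sT\prod_{x\text{ good}}(\mathsf a_X-\lambda_x)$ vanishes on $\Sigma_j$. Hence a power of it lies in the ideal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{L2}]
Let $\Phi=\Phi_r$. By Prop.~\ref{supp}, at every place $v'\notin S$ a power of the maximal ideal of $\Psi_{v'}$ kills $\Phi$.

We first show that $\Phi$ is an automorphic form. This is a variant of \cite[Theorem 3.1]{It25}. Let $M$ be a standard Levi subgroup, with split center $A_M$, and let $\sigma$ be a cuspidal representation of $M(\BA)$ which is trivial on the real vector group $A_M^+$. Pairing the constant term of $\Phi$ with a cusp form in $\sigma$ gives a smooth function on $A_M^+$. The algebra $\BT_{v'}$ acts on it through the group algebra of a lattice in $A_M^+$, and this group algebra is finite over the image of $\BT_{v'}$. Two places of different residue characteristics give lattices with dense sum. So the translates of this function span a finite-dimensional space, and it is an exponential polynomial.

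An exponent $\lambda$ can occur only if $\sigma\otimes e^\lambda$ induces the Hecke eigenvalues of $\Psi$. By (A) and \cite{JS81}, and since the level and the $K$-types are fixed, there are finitely many such pairs $(\sigma,\lambda)$. Thus an ideal of finite codimension in the center of the enveloping algebra kills all cuspidal components of $\Phi$. It then kills $\Phi$, by the argument of \cite[I.3.7]{MW95}.

Now apply Prop.~\ref{reg} with $j=r$. The operator $\sT$ is invertible on $\BT_v\Phi$, so $\mathsf p_X(\mathsf a_X)\Phi_X$ is negligible. Along the powers of $a_e$ this function is an exponential polynomial, and hence it is zero. So the exponents of $\Phi$ along the center of $\GL(X)$ have real part $\leq0$.

Suppose that $\Phi$ is not square-integrable. In Lemma \ref{lang} we then have $\lambda_i\geq0$ and $\sum e_i\lambda_i\leq0$. By \eqref{shape}, $\Psi=Y+Y^\vee+\Psi_0$, where $Y$ is a nonzero sum of segments of center $0$. This is impossible, because the segments of $\Psi$ are self-dual and distinct. Hence $\Phi\in\CA_\Psi$.
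\end{proof}

\section{The doubling integral on the discrete spectrum}

Let $\mathcal O=P\backslash PU\,t(1,G)$. It consists of the flags whose member of dimension $km$ is complementary to $\BV_{>k-n}$ for $k<n$, and to $\BV_{>0}\oplus V'$ for $k=n$. Thus $\mathcal O$ is the affine open set where certain Pl\"ucker coordinates do not vanish. It is stable under $t(G\times G)$ and isomorphic to $((U\cap P)\backslash U)\times G$. Put
\begin{align*}
f^\psi_\bs(h)&=\int_{[U\cap P]}f_\bs(uh)\psi_U^{-1}(u)\,du,\\
\phi_\bs(x)&=\int_{(U\cap P)(\BA)\backslash U(\BA)}f^\psi_\bs(u\,t(1,x))\psi_U^{-1}(u)\,du .
\end{align*}
The first integral applies the $(n_i,m)$ coefficient to each $\Delta_i$. By \cite[\S2.2]{CFGK19}, this coefficient is nonzero and invariant under the diagonal $\SL_m(\BA)$, and it factors outside $S$ into local functionals equal to $1$ on the spherical vectors. Also, $\Delta_{i,v}$ is induced from the characters $\chi\circ\det_{\GL_m}$, $\chi\in\tau_{i,v}$.

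On $\mathcal O(\BA)$, the Pl\"ucker heights are at least $1$, and their product dominates a positive power of the norm. Hence, if the real part of $\bs$ is far enough in the dominant cone, $\phi_\bs$ is given by an absolutely convergent integral, and is integrable on $G(\BA)$ against any prescribed power of the norm.

Let $\varrho_k$ be $\mathrm{Sym}^2$ for odd $m-k$, and $\wedge^2$ for even $m-k$. Put $D_j(s)=\prod_{k=1}^mL(2s+k,\tau_j,\varrho_k)$, with the extra factor $L(s+\frac{m+1}2,\tau_j)$ in the symplectic case. Define, locally or outside $S$,
$$
\Lambda_j(\bs)=\frac{L(s_j+\frac12,\Psi\times\tau_j)}{D_j(s_j)\prod_{i<j}\prod_{k=1}^mL(s_j+s_i+k,\tau_i\times\tau_j)L(s_j-s_i+k,\tau_i\times\tau_j)}.
$$
The following local statement is proved in Sec.~7 and~8.

\begin{prop}\label{loc}
Let $v\notin S$ be arbitrary, and let $f_v^0$ be the normalized spherical section.
\begin{enumerate}
\item Let $\sT_0=\prod_iL(s_i+\frac12,c\times\tau_{i,v})^{-1}\in\BT_v$. For some $A$, the section $\sT_0^Af_v^0$ has the same image in the $(U,\psi_U)$-coinvariants as a section supported in $\mathcal O(F_v)$.
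\item If $c(\pi_v)=\Psi_v$, the local factor of $\phi_\bs$ acts on the spherical vector of $\pi_v$ by the scalar $\prod_j\Lambda_{j,v}(\bs)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{pair}]
Let $\varphi=\jmath(w)$. Enlarge $S$ so that $w$ is spherical and $c(\pi_v)=\Psi_v$ outside $S$. For now, $f$ is any smooth section.

\emph{The regularized integrals.} By \cite[I.4.1, I.4.11]{MW95}, there is an $\eta>0$ such that $|\varphi(pk)|\leq C\delta_B(p)^{1/2}\|p\|^{-\eta}$ on $\mathfrak S_\kappa K$. So any function satisfying \eqref{temp} with $2\epsilon<\eta$ can be integrated against $\varphi$. Near a generic point, take $\sT$ as in Prop.~\ref{reg}, apply Lemma \ref{growth}, and define
$$
\mathcal L_j(\bs)=\sT(\bs,\Psi_v)^{-1}\int_{[G]}(\sT\Phi_j)(h)\varphi(h)\,dh .
$$
This does not depend on $\sT$, since the elements of $\BT_v$ commute and are their own transposes. Hence $\mathcal L_j$ is holomorphic on the set of generic points, which is connected.

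Near a generic point of the hyperplane $s_{j+1}=b_{j+1}/2$, the same argument applies to the holomorphic family $(s_{j+1}-b_{j+1}/2)\Phi_j$. Thus $\mathcal L_j$ has at most a simple pole there, with residue $\mathcal L_{j+1}$. For $j=r$, the operator $\sT$ is invertible on $\BT_v\Phi_r$. So $\Phi_r$ itself satisfies \eqref{temp}, and
\begin{equation}\label{iter}
\int_{[G]}\Phi_r(h)\varphi(h)\,dh=\Res_{s_r=b_r/2}\cdots\Res_{s_1=b_1/2}\,\mathcal L_0(\bs).
\end{equation}

\emph{The unfolding.} Let $\bs$ be generic and far in the dominant cone. Let $\Phi^\circ$ be the part of $\Phi_0$ coming from the terms of the Eisenstein series indexed by $\mathcal O(F)$. Since $t(g,g)$ lies in $P$ and leaves $f^\psi_\bs$ invariant,
$$
\Phi^\circ(h)=\sum_{\gamma\in G(F)}\phi_\bs(g^{-1}\gamma h).
$$
Both $\Phi_0$ and $\Phi^\circ$ depend only on the image of $f_v$ in the $(U,\psi_U)$-coinvariants, and they agree when $f_v$ is supported in $\mathcal O(F_v)$. By Prop.~\ref{loc}(1), $\sT_0^A\Phi_0=\sT_0^A\Phi^\circ$. As $\sT_0(\bs,\Psi_v)\neq0$ for generic $\bs$, we get
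\begin{equation}\label{unfold}
\mathcal L_0(\bs)=\int_{G(\BA)}\phi_\bs(x)\varphi(gx)\,dx=\jmath(\pi(\phi_\bs)w)(g).
\end{equation}

Let $f$ be $K_H$-finite. Then $\phi_\bs$ is $K$-finite on both sides, and the operators $\pi(\phi_\bs)$ lie in a fixed finite-dimensional space of operators of finite rank. Their matrix entries are linear combinations of finitely many functions \eqref{unfold}. So they continue analytically and have iterated residues, which define an operator $Z_\pi(f)$. It depends only on the abstract representation $\pi$. By \eqref{iter} and \eqref{unfold}, it satisfies the required identity for every $\jmath$.

\emph{Nonvanishing.} Take $g=1$ and $\varphi(1)\neq0$. At the places of $S$, take a smooth section supported in $\mathcal O$, of the following form. On the product of $G$ with a complement of $U\cap P$ in $U$, it is a fixed compactly supported function times a vector with nonzero $(n_i,m)$ coefficients. The $S$-component of $\phi_\bs$ is then independent of $\bs$, and can be any element of $C_c^\infty(G(F_S))$. By Prop.~\ref{loc}(2), we can arrange that $\mathcal L_0=\prod_j\Lambda_j^S$.

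Put $s_i=b_i/2$ in $\Lambda^S_j$ for $i<j$, and abbreviate $L_{ij}(s)=L^S(s,\tau_i\times\tau_j)$. The numerator of $\Lambda_j^S$ is $\prod_i\prod_{k=1}^{b_i}L_{ij}(s_j-\frac{b_i}2+k)$. Its factors with $i<j$ cancel against the denominator, and we are left with
$$
\frac{\prod_{i\geq j}\prod_{k=1}^{b_i}L_{ij}(s_j-\frac{b_i}2+k)}{D_j^S(s_j)\prod_{i<j}\bigl(\prod_{k=1}^mL_{ij}(s_j+\frac{b_i}2+k)\prod_{k=b_i+1}^mL_{ij}(s_j-\frac{b_i}2+k)\bigr)} .
$$
At $s_j=b_j/2$, all arguments in the denominator exceed $1$, and all arguments in the numerator are at least $1$. By \cite{JS81,Sh81}, every factor is finite and nonzero, except for the simple pole of $L_{jj}$ at $1$. Here we use that the segments $\tau_i[b_i]$ are distinct. Hence \eqref{iter} is nonzero for this section.

The left side of \eqref{iter} is a pointwise limit of continuous linear functionals on the Fr\'echet space of entire sections of a given level. So it is continuous, by the Banach--Steinhaus theorem. By density, it is nonzero for some $K_H$-finite section.
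\end{proof}

\section{The unramified places I: twisted Jacquet modules}

We fix any $v\notin S$ and drop it from the notation. Let $J$ be the exact functor of $(U,\psi_U)$-coinvariants. We say that a smooth representation of $G$ is \emph{supported} on a closed set of Satake parameters if a power of the ideal of this set kills its $K$-invariants. This property passes to subquotients and finite extensions, and it is compatible with parabolic induction. All the powers below are bounded independently of the inducing characters.

\begin{lem}\label{kudla}
Let $V$ be any symplectic or quadratic space with a self-dual lattice, with $\rho$ as in Sec.~1. Let $d\geq0$ and $b=2\rho+1-2d\geq1$. Then the Schwartz space $\mathcal S(V^d)$ is supported on $\{c\supset1[b]\}$.
\end{lem}

\begin{proof}
If $V$ is anisotropic, then $b=1$ and every parameter contains $1$. Otherwise let $V_1$ be the reduction of $V$ by an isotropic line. The $K$-invariants inject into the corresponding normalized Jacquet module. By \cite[Theorem 2.8]{K86}, this module has the quotient $\nu^{d-\rho}\otimes\mathcal S(V_1^d)$. As a representation of the group of $V_1$, the kernel is a sum of copies of $\mathcal S(V_1^{d-1})$, and it is zero if $d=0$. Since $d-\rho=-(b-1)/2$, the lemma follows by induction.
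\end{proof}

Filtrations like the following one occur in \cite{C21,GK23,GS22,H26}. We need it for blocks of unequal sizes and for flags which do not end in a Lagrangian subspace.

\begin{lem}\label{orbits}
Let $I$ be induced to $H$ from the stabilizer of an isotropic flag $L_1\subset\cdots\subset L_n$, with $\dim L_i/L_{i-1}=d_i\geq0$. Let the inducing character be $\bigotimes_i\chi_i\circ\det$, with $\chi_i$ unramified, and trivial on the classical factor. For $n'\leq n$ and integers $e_i\geq\max(0,d_i-m)$, put
$$
y=\sum_{i\leq n'}\chi_i\seg{\tfrac{m-d_i}2}{\tfrac{m-d_i}2+e_i}.
$$
In each of the following cases, $J(I)$ has a finite filtration by $G$-modules with the stated property.
\begin{enumerate}
\item If $\sum d_i=nm$, each quotient is supported on a set $\{c\supset y+y^\vee\}$, with $n'=n$. If all $d_i=m$, then $y\neq0$ except for the submodule coming from the open orbit of $U\,t(1,G)$.
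\item If $\sum_{i<n}d_i=(n-1)m$ and $d_n=d\leq\rho$, each quotient is supported on a set $\{c\supset y+y^\vee+1[2\rho+1-2d]\}$, with $n'=n-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $U$-orbit of flags contains a unique graded flag. Filter $I$ by the Bruhat cells of the normalizer of $U$. As in \cite[\S5]{BZ77}, integration over the $U$-orbits identifies the coinvariants of a cell with the compactly supported sections of a line bundle. Its base is the set of graded flags in the cell whose stabilizer in $U$ lies in the kernel of $\psi_U$. This condition says that $\theta$ lies in the nilradical of the stabilizer of the flag, that is,
\begin{equation}\label{relevant}
\theta L_i\subset L_{i-1},\qquad\theta L_n^\perp\subset L_n .
\end{equation}
Thus $L_i\subset\ker\theta^i$. Hence no $L_i$ contains a vector of positive weight, and for $i<n$ the weight zero part of $L_i$ is $X_i=L_i\cap V'$. Define $X_n$ by the same formula, and put
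$$
e_i=\dim X_i/X_{i-1},\qquad\ell_i=\dim L_i/X_i .
$$
The projection of $L_i$ to $V\otimes W$ has dimension $\ell_i$, and $\theta$ maps it into that of $L_{i-1}$. The kernel of $\theta$ on $V\otimes W$ has dimension $m$. So $d_i-e_i=\ell_i-\ell_{i-1}\leq m$.

Filter further according to the $G$-orbit of the flag $X_1\subset\cdots\subset X_{n'}$. Each quotient is then induced from the stabilizer $Q$ of such a flag, with Levi part $\prod\GL_{e_i}\times G_0$. Here $G_0$ is the group of $V_0=X_{n'}^\perp/X_{n'}$, formed inside $V'$. The kernel of $Q\to G_0$ fixes every graded flag $L_\bullet$ lying over $X_\bullet$. So it acts by a character, which we now compute.

Take the cocharacter which scales a vector of $X_i\setminus X_{i-1}$, and scales a dual vector inversely. The modulus character of the stabilizer of $L_\bullet$, divided by $\delta_Q$, has exponent $(2n-1)m-\ell_i-\ell_{i-1}$ on it. On the tangent space of the $U$-orbit of $L_\bullet$, it has weight $+1$ with multiplicity $\ell_{i-1}$, and weight $-1$ with multiplicity $(n-1)m$. The normalized inducing character on $\GL_{e_i}$ is therefore $\chi_i\circ\det$ times $\nu$ to the power
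$$
\tfrac12\bigl((2n-1)m-\ell_i-\ell_{i-1}\bigr)+\ell_{i-1}-(n-1)m=\tfrac12(m-d_i+e_i).
$$
Its Satake parameter is the $i$-th segment of $y$. If all $d_i=m$ and $X_n=0$, then \eqref{relevant} forces $L_i=L^{(i)}$ for $i<n$, and the weight zero part of $L_n$ is the graph of an element of $G$. This is the open orbit. We have proved (1).

In case (2), put $L=L_n$. Since $L^\perp\supset\BV_{<0}$, \eqref{relevant} shows that $L\cap(V\otimes W)$ contains $\BV_{\leq-2}$, $L_{-1}$ and $\theta((L^\perp)_1)$, where the subscripts now denote weights. For $n\geq2$, the dimensions of the last two spaces add up to $m$. So $L\cap(V\otimes W)$ has dimension at least $(n-1)m$, and the projection of $L$ to $V'$ has dimension at most $d$. Its image $X''$ in $V_0$ has dimension at most $d-e$, where $e=\dim X_{n-1}$.

Filter by the finitely many $G_0$-orbits of $X''$. The pointwise stabilizer $R\subset G_0$ of $X''$ acts trivially on $L$. The only graded piece of the flag on which it acts nontrivially is $(L^\perp/L)_0$, which has a non-degenerate invariant form. So all modulus characters are trivial on $R$, and $R$ acts trivially on the line bundle. The resulting representation of $G_0$ is thus a quotient of a sum of copies of $C_c^\infty(R\backslash G_0)$. The latter is a subquotient of $\mathcal S(V_0^{d-e})$. Since $V_0$ has $\rho-e$ in place of $\rho$, Lemma \ref{kudla} gives (2).
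\end{proof}

\begin{proof}[Proof of Prop.~\ref{loc}(1)]
Write each $\Delta_i\nu^{s_i}$ as a representation induced from characters, and apply Lemma \ref{orbits}(1) with all $d_i=m$. Away from the open orbit, $c$ contains $\chi\nu^{s_i+1/2}$ for some $i$ and some $\chi\in\tau_i$. There $\sT_0$ vanishes. The open orbit for the finer flags projects into $\mathcal O$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{supp}]
By density we may assume that $f$ is $K_H$-finite. The module $\CE_j$ is semisimple, by Prop.~\ref{res}. So we may replace it in \eqref{stage} by an irreducible unramified representation with parameter $\Psi_j^+$. It suffices to show that $J$ of the resulting induced representation is supported on $\{c\supset\Psi_{\leq j}\}$. As in \cite{GS22}, we do this by rearranging the inducing characters.

Consider the pairs $(\chi,b_i)$, with $i\leq j$ and $\chi\in\tau_i$, counted with multiplicity. If $\chi^2\neq1$, match $(\chi,b_i)$ with $(\chi^{-1},b_i)$. If $\tau_i$ is of symplectic type, its characters of square $1$ have even multiplicities, and we match them with each other. For $\tau_i$ of orthogonal type, all the $b_i$ have the same parity, and we match equal characters as far as possible. At most one pair $(1,b)$ and one pair $(\eta,b')$ remain, where $\eta$ is the unramified quadratic character. If $G$ is symplectic, our assumption ensures that the second does not occur.

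To a match $(\chi,b),(\chi^{-1},b')$, attach the two characters of general linear groups whose Satake parameters are
$$
\chi\seg{-\tfrac{m+b'}2}{\tfrac{m+b}2},\qquad\chi\seg{-\tfrac{m-b'}2}{\tfrac{m-b}2}.
$$
Together with their duals, they account for the corresponding part of $\Psi_j^+$. The two blocks have sizes $m\pm\frac{b+b'}2$. In Lemma \ref{orbits}, the first contributes to $y$ a segment containing $\chi\seg{-b'/2}{b/2}$. So it contributes at least $\chi[b]+\chi^{-1}[b']$ to $y+y^\vee$. The factors $\Delta_i\nu^{s_i}$ with $i>j$ give blocks of size $m$. If no pair remains, our representation is a subquotient of a representation as in Lemma \ref{orbits}(1), and we are done.

To a remaining pair $(1,b)$, attach a last block of size $d=\rho-\frac{b-1}2$, with parameter $1\seg{\frac{m-b}2-d}{\frac{m-b}2}$. Attach also the trivial representation of the classical factor, which has $2m-2d$ variables. Together they have the parameter $1[m+b]+1[m-b]$, plus $1[1]$ in the symplectic case. Now Lemma \ref{orbits}(2) adds $1[b]$ to the contributions of the matched pairs.

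Suppose finally that $G$ is orthogonal and $(\eta,b')$ remains. Attach to it the block $\eta\nu^{b'/2}$ of size $m$. The argument above shows that $c$ contains $\Psi_{\leq j}-\eta[b']$. Now twist by $\eta$ composed with the spinor norm, which multiplies all Satake parameters by $\eta$, and repeat. We find that $c$ also contains $\Psi_{\leq j}$, with $1[b]$ removed if $(1,b)$ remains. Since $1[b]$ and $\eta[b']$ are disjoint, $c\supset\Psi_{\leq j}$.
\end{proof}

\section{The unramified places II: the local integral}

For split $G$, the computation below is due to Cai, Friedberg, Ginzburg and Kaplan; see \cite{CFGK19} and \cite[\S1]{GS22}. We need it for all unramified $G$, and with the normalization of Jacquet integrals. We deduce it from the case $n=1$ by the method of Casselman and Shalika \cite{CS80}.

Let $I(\chi)$ be the representation of Lemma \ref{orbits} for the flag $L^{(1)}\subset\cdots\subset L^{(n)}$, with spherical vector $f^0$. Let $\pi$ be an unramified representation of $G$, with zonal spherical function $\omega$. For $f$ fixed by $t(1,K)$, put
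$$
Z_\chi(f)=\int_G\int_Uf(u\,t(1,x))\psi_U^{-1}(u)\omega(x)\,du\,dx .
$$
For $n=1$, these integrals satisfy a functional equation with respect to the standard intertwining operator, and
$$
Z_\chi(f^0)=\frac{L(\frac12,\pi\times\chi)}{\mathsf d_1(\chi)},\qquad\mathsf d_1(\chi)=\prod_{k=1}^{[m/2]}L(m+1-2k,\chi^2),
$$
where $\mathsf d_1$ has the extra factor $L(\frac{m+1}2,\chi)$ in the symplectic case \cite{PSR87,LR05}. In general, put
$$
\mathsf d(\chi)=\prod_i\mathsf d_1(\chi_i)\prod_{i<i'}\prod_{k=1}^mL(k,\chi_i\chi_{i'})L(k,\chi_i\chi_{i'}^{-1}).
$$

\begin{prop}\label{unram}
We have $Z_\chi(f^0)=\prod_iL(\frac12,\pi\times\chi_i)/\mathsf d(\chi)$.
\end{prop}

\begin{proof}
Identify $\chi_i$ with $\chi_i(\varpi)$. By the description of the open orbit through Pl\"ucker coordinates, $Z_\chi(f^0)$ is a convergent power series in $\chi_1/\chi_2,\dots,\chi_{n-1}/\chi_n,\chi_n$, with constant term $1$. Its coefficients are polynomial in the Satake parameter of $\pi$, so we may assume that $\pi$ is tempered.

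Lemma \ref{orbits} holds, with the same proof, over the ring of Laurent polynomials in $\chi$. It shows that $Z_\chi(f^0)$ becomes a Laurent polynomial after multiplication by a power of $\prod_iL(\frac12,\pi\times\chi_i)^{-1}$. It also shows that, where this product is nonzero, $Z_\chi$ is the unique Hecke eigenfunctional on $J(I(\chi))^K$, with the eigenvalues of $\pi$, which is given by the integral on sections supported in the open orbit.

Let $\sigma$ be a simple reflection of the group of signed permutations of the $\chi_i$, and let $P_\sigma$ be the corresponding larger parabolic subgroup. The normalized intertwining operator $I(\chi)\to I(\sigma\chi)$ preserves the condition of being supported over the open orbit in $P_\sigma\backslash H$. On such sections, $Z_\chi$ is the integral of a functional of rank one against a compactly supported density.

For $\sigma:\chi_n\mapsto\chi_n^{-1}$, this functional is the integral for $n=1$. (When $m$ is odd, we compose the operator with conjugation by $1\oplus(-1_{V'})$, which fixes $\psi_U$ and commutes with $t(G\times G)$.) For the transposition of $\chi_i$ and $\chi_{i+1}$, it is the $(2,m)$ Jacquet integral on $\GL_{2m}$, which is unique up to a scalar \cite[\S2.2]{CFGK19}. Its spherical value is $\prod_{k=1}^mL(k,\chi_i\chi_{i+1}^{-1})^{-1}$. Indeed, the Godement section of the characteristic function of the integral $m\times2m$ matrices has Jacquet integral $1$, and takes the reciprocal of this value at the identity.

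In both cases the functional of rank one, divided by its spherical value, is invariant under the intertwining operator. By uniqueness, so is $Z_\chi$ divided by the same value. Hence
$$
Z^*(\chi)=Z_\chi(f^0)\,\mathsf d(\chi)\prod_iL(\tfrac12,\pi\times\chi_i)^{-1}
$$
is invariant under all signed permutations, and in particular under $\chi\mapsto\chi^{-1}$. On each of its polar divisors, one of the monomials $\chi_i$, $\chi_i\chi_{i'}^{\pm1}$ $(i<i')$ is a constant of absolute value greater than $1$. Inversion takes such a divisor to one which is not of this form. So $Z^*$ is a Laurent polynomial. It is also a power series in the variables above, with constant term $1$. Being invariant under inversion, it equals $1$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{loc}(2)]
Let $\chi_n$ tend to $0$ in Prop.~\ref{unram}, with the ratios of the $\chi_i$ fixed. We find that the $(n,m)$ Jacquet integral on $\GL_{nm}$ has the spherical value
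$$
\prod_{i<i'}\prod_{k=1}^mL(k,\chi_i\chi_{i'}^{-1})^{-1}.
$$
For the characters of one $\tau_j$, this value is nonzero, since their exponents lie in $(-\frac12,\frac12)$. So the normalized functional on $\Delta_j$ is the Jacquet integral divided by this value.

Now let $\chi$ list the characters of $\tau_r\nu^{s_r},\dots,\tau_1\nu^{s_1}$. By the uniqueness statement in the last proof, the required scalar is $Z_\chi(f^0)$ divided by these $r$ values. The division removes from $\mathsf d(\chi)$ the factors $L(k,\chi_i\chi_{i'}^{-1})$ for which both characters belong to the same $\tau_j$. What remains is $\prod_j\Lambda_j(\bs)$. This completes the proof of Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{CFGK19}
\bibitem[A13]{A13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[AG+24]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'{\i}nguez, S. W. Shin, \emph{Local intertwining relations and co-tempered A-packets of classical groups}, arXiv:2410.13504.
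\bibitem[BL24]{BL24} J. Bernstein, E. Lapid, \emph{On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. 37 (2024).
\bibitem[BZ77]{BZ77} I. N. Bernstein, A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. ENS 10 (1977).
\bibitem[C21]{C21} Y. Cai, \emph{Twisted doubling integrals for classical groups}, Math. Z. 297 (2021).
\bibitem[CFGK19]{CFGK19} Y. Cai, S. Friedberg, D. Ginzburg, E. Kaplan, \emph{Doubling constructions and tensor product $L$-functions: the linear case}, Invent. Math. 217 (2019).
\bibitem[CS80]{CS80} W. Casselman, J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. 41 (1980).
\bibitem[CZ25]{CZ25} R. Chen, J. Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, arXiv:2103.07956.
\bibitem[DM78]{DM78} J. Dixmier, P. Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. 102 (1978).
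\bibitem[F98]{F98} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. ENS 31 (1998).
\bibitem[GK23]{GK23} D. Gourevitch, E. Kaplan, \emph{Multiplicity one theorems for the generalized doubling method}, with an appendix by A. Aizenbud and D. Gourevitch, arXiv:1909.08382.
\bibitem[GRS11]{GRS11} D. Ginzburg, S. Rallis, D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[GS22]{GS22} D. Ginzburg, D. Soudry, \emph{Double descent in classical groups}, J. Number Theory 235 (2022); arXiv:2008.02462.
\bibitem[H26]{H26} A. X. Hou, \emph{Twisted Jacquet modules and induction from Speh representations}, arXiv:2610.12221.
\bibitem[HD26]{HD26} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[Ic01]{Ic01} A. Ichino, \emph{On the regularized Siegel--Weil formula}, J. reine angew. Math. 539 (2001).
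\bibitem[Is24]{Is24} H. Ishimoto, \emph{The endoscopic classification of representations of non-quasi-split odd special orthogonal groups}, arXiv:2301.12143.
\bibitem[It25]{It25} N. Ito, \emph{The square-integrability of double descent}, arXiv:2508.12489.
\bibitem[JLZ13]{JLZ13} D. Jiang, B. Liu, L. Zhang, \emph{Poles of certain residual Eisenstein series of classical groups}, Pacific J. Math. 264 (2013).
\bibitem[JS81]{JS81} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).
\bibitem[K86]{K86} S. Kudla, \emph{On the local theta-correspondence}, Invent. Math. 83 (1986).
\bibitem[KR94]{KR94} S. Kudla, S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).
\bibitem[L08]{L08} E. Lapid, \emph{A remark on Eisenstein series}, in: Eisenstein series and applications, Progr. Math. 258, 2008.
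\bibitem[LR05]{LR05} E. Lapid, S. Rallis, \emph{On the local factors of representations of classical groups}, in: Automorphic representations, $L$-functions and applications, de Gruyter, 2005.
\bibitem[MW89]{MW89} C. M{\oe}glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. ENS 22 (1989).
\bibitem[MW95]{MW95} C. M{\oe}glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[PSR87]{PSR87} I. Piatetski-Shapiro, S. Rallis, \emph{$L$-functions for the classical groups}, Lecture Notes in Math. 1254, 1987.
\bibitem[Sh81]{Sh81} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).
\bibitem[Shi24]{Shi24} S. W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essential Number Theory 3 (2024).
\end{thebibliography}
\end{document}
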